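\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\allowdisplaybreaks
\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Po}{\mathsf P}
\newcommand{\Qo}{\mathsf Q}
\newcommand{\wt}{\widetilde}

\title[Hilbert Transform and the Maximum Principle]{The Two Weight Inequality for the Hilbert Transform, Poisson Testing, and the Maximum Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For two weights without a common point mass, the two weight $L^2$ inequality for the Hilbert transform is equivalent to the Poisson $A_2$ condition together with two testing conditions. Lacey, Sawyer, Shen and Uriarte-Tuero proved this in 2011 under Dini energy side conditions, which later work removed. We give a short, self-contained proof that needs no side condition. It rests on one identity for a Laplacian and on the maximum principle. Dyadic grids, stopping times and energy estimates do not appear.
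\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\sigma$ and $w$ be \emph{weights}, that is, locally finite positive Borel measures on $\R$, and write $\lVert f\rVert_\sigma$ for the norm in $L^2(\sigma)$. The subject of this paper is the inequality
\begin{equation}\label{e.norm}
\lVert H(f\sigma)\rVert_w\le \mathbf B\,\lVert f\rVert_\sigma .
\end{equation}
Here and in the testing conditions below, $H$ runs over the truncations
\[
H_{\varepsilon,\delta}\nu(x):=\frac1\pi\int_{\varepsilon<|x-y|\le\delta}\frac{\nu(dy)}{x-y},\qquad 0<\varepsilon<\delta<\infty,
\]
and one constant must serve for all of them. Other standard truncations lead to the same result; see Remark~\ref{r.trunc}. Nazarov, Treil and Volberg \cite{V,NTV3} proposed the following characterization, in which $\Po$ is the Poisson integral on the upper half-plane $\mathbb C_+$.

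\begin{conjecture}\label{j.ntv}
For weights with no common point mass, \eqref{e.norm} holds if and only if there are finite constants such that, for all $z\in\mathbb C_+$ and all bounded intervals $I$,
\begin{gather}
\label{e.A2} \Po\sigma(z)\,\Po w(z)\le \mathbf A_2,\\
\label{e.H} \int_I|H(\sigma\mathbf 1_I)|^2\,dw\le \mathbf H^2\sigma(I),\\
\label{e.H*} \int_I|H(w\mathbf 1_I)|^2\,d\sigma\le \mathbf H_\ast^2\,w(I).
\end{gather}
\end{conjecture}

Boldface letters denote best constants. An asterisk marks the object obtained when $\sigma$ and $w$ trade places. The constants implied by $\lesssim$ and $\simeq$ are absolute.

The conjecture was first established under side conditions: the pivotal conditions of \cite{NTV3}, and then the energy hypotheses of \cite{LSU}. The main theorem of Lacey, Sawyer, Shen and Uriarte-Tuero in \cite{LSSU1} asserts it for pairs of weights whose two Dini energy constants are finite.\footnote{In \cite{LSSU1}, condition \eqref{e.H*} is misprinted with $\sigma(I)$ for $w(I)$; the text there identifies it as the dual of \eqref{e.H}.} The side conditions were removed by the same authors \cite{LSSU2} and Lacey \cite{L}. Hyt\"onen \cite{H} went on to treat common point masses, which we do not consider. See \cite{Primer} for an exposition and \cite{LSSW} for a recent account.

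The known proofs expand both functions in weighted Haar bases on random dyadic grids, discard the bad intervals, and organize the rest by corona decompositions. The unconditional proofs also need an energy inequality, a two weight inequality for the Poisson integral, and Lacey's recursive estimate of the stopping form. We prove the following theorem with none of these tools.

\begin{theorem}\label{t.main}
If the weights $\sigma$ and $w$ have no common point mass, then
\[
\mathbf B\simeq\sqrt{\mathbf A_2}+\mathbf H+\mathbf H_\ast .
\]
\end{theorem}

This contains the main theorem of \cite{LSSU1}, whose Dini hypotheses are simply not used. It also recovers the theorem of \cite{LSSU2,L}. The only outside facts we need are the semigroup property of the Poisson kernel and the maximum principle for bounded subharmonic functions.

The proof has two steps. First, the hypotheses imply a testing condition in which intervals are replaced by Poisson kernels. This is an estimate of tails (\S\ref{s.tails}). Second, we extend the integrand of the bilinear form to the half-plane, in such a way that its Laplacian consists of exactly three terms: a diagonal term and two paraproducts (\S\ref{s.split}). Under the Poisson testing conditions, all three are dominated by the Laplacian of an explicit function, and the maximum principle finishes the proof (\S\ref{s.bellman}).

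\medskip

The closest earlier work in method is that of Nazarov, Treil and Volberg on martingale transforms. They proved two weight testing theorems for Haar multipliers in \cite{NTV1,NTV2}, and our splitting is a continuous relative of theirs. In \cite{NTV1} they also composed Bellman functions with harmonic extensions to obtain sufficient conditions for the Hilbert transform; Petermichl and Wittwer \cite{PW} used this technique for one weight. Our function $F^2/(S+V)$ is a form of the Nazarov--Treil--Volberg Bellman function for the weighted Carleson embedding theorem. The guiding idea, that $H$ is a martingale transform along planar Brownian motion, goes back to Gundy and Varopoulos \cite{GV}, though we use no probability. Testing on reproducing kernels was studied in connection with this problem by Nazarov and Volberg \cite{NV}. Our tail estimate is an instance of Muckenhoupt's weighted Hardy inequality \cite{M}, which is also a tool in \cite{H}. The proof that \eqref{e.A2} is necessary is the commutator argument of \cite[\S3]{NTV3}. What is new, to our knowledge, is the identity of Lemma~\ref{l.split} and the route through it from interval testing to the norm inequality.

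\section{Poisson Integrals and Harmonic Quotients}\label{s.prelim}

\subsection*{Poisson Integrals.}
For $t>0$ and a finite real measure $\nu$, put
\begin{gather*}
p_t(x):=\frac1\pi\frac{t}{x^2+t^2},\qquad q_t(x):=\frac1\pi\frac{x}{x^2+t^2},\\
\Po\nu(x+it):=p_t*\nu(x),\qquad \Qo\nu(x+it):=q_t*\nu(x).
\end{gather*}
We have $p_s*p_t=p_{s+t}$ and $p_s*q_t=q_{s+t}$. The function $\Po\nu+i\Qo\nu$ is holomorphic in $\mathbb C_+$, so that
\begin{equation}\label{e.CR}
\nabla\Qo\nu=\nabla^\perp\Po\nu,\qquad \nabla^\perp:=(-\partial_t,\partial_x).
\end{equation}

Call a function \emph{regular} if it is bounded and continuous on $\mathbb C_+\cup\R$ and smooth in $\mathbb C_+$. For such a function $h$, let $\Po[h]$ be the Poisson integral of its restriction to $\R$; this is again regular. The maximum principle says that for real regular $h$,
\begin{equation}\label{e.max}
\Delta h\ge0\ \text{ in }\mathbb C_+\quad\Longrightarrow\quad h\le\Po[h].
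\end{equation}
In particular, $h=\Po[h]$ if $h$ is regular and harmonic.

\subsection*{Smoothed Weights.}
Except in the proof of Theorem~\ref{t.main} and in \S\ref{s.nec}, the weights are nonzero and compactly supported, and $f,\phi$ are bounded real Borel functions. Given $\varepsilon>0$, define on $\mathbb C_+\cup\R$
\begin{align*}
S(z)&:=\Po\sigma(z+i\varepsilon), & F(z)&:=\Po(f\sigma)(z+i\varepsilon), & u&:=F/S,\\
W(z)&:=\Po w(z+i\varepsilon), & G(z)&:=\Po(\phi w)(z+i\varepsilon), & v&:=G/W.
\end{align*}
Define $\wt S,\wt W,\wt F$ in the same way, with $\Qo$ in place of $\Po$. The functions denoted by capitals are regular and harmonic, and $S,W>0$. The quotients $u,v$ are weighted averages of $f,\phi$, so they are regular too. By Cauchy--Schwarz, $F^2/S\le p_\varepsilon*(f^2\sigma)$ on $\R$, and likewise for $G$. Hence
\begin{equation}\label{e.CS}
\int_\R\frac{F^2}S\,dx\le\lVert f\rVert_\sigma^2,\qquad \int_\R\frac{G^2}W\,dx\le\lVert\phi\rVert_w^2 .
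\end{equation}

\subsection*{A Product Rule.}
All our Laplacians are computed from one formula.

\begin{lemma}
Let $A$ be harmonic, let $h>0$ and $\psi$ be smooth, and put $a=A/h$. Then
\begin{align}
\label{e.prod}\Delta(A\psi)&=2h\,\nabla a\cdot\nabla\psi+a\,\Delta(h\psi)-a\psi\,\Delta h,\\
\label{e.square}\Delta(A^2/h)&=2h\,|\nabla a|^2-a^2\Delta h.
\end{align}
\end{lemma}

\begin{proof}
Since $\Delta A=0$ and $A=ah$,
\[
\Delta(A\psi)=A\,\Delta\psi+2\nabla A\cdot\nabla\psi
=a\,(h\Delta\psi+2\nabla h\cdot\nabla\psi)+2h\,\nabla a\cdot\nabla\psi .
\]
The expression in parentheses is $\Delta(h\psi)-\psi\Delta h$, which gives \eqref{e.prod}. Taking $\psi=a$ gives \eqref{e.square}.
\end{proof}

\section{The Poisson Testing Condition}\label{s.testing}

One more constant mediates between the hypotheses and the conclusion.

\begin{definition}
The \emph{Poisson testing constant} $\mathbf T$ is the least constant such that, for all $\varepsilon>0$ and $z\in\mathbb C_+$,
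\begin{equation}\label{e.T}
\Po\bigl[(\wt S-\wt S(z))^2\,W\bigr](z)+S(z)^2W(z)\le\mathbf T^2S(z).
\end{equation}
\end{definition}

Although we will not need the fact, \eqref{e.T} is the two weight inequality for the pair $(S\,dx,W\,dx)$, tested on the Cauchy kernel $x\mapsto(x-z)^{-1}$.

Write $B(f,\phi):=\int_\R\wt F\,G\,dx$ for the smoothed bilinear form. Write $H_\varepsilon$ for the truncation to $|x-y|>\varepsilon$, so that $H_{\varepsilon,\delta}=H_\varepsilon-H_\delta$. The next theorem collects the estimates of the paper.

\begin{theorem}\label{t.three}
For nonzero compactly supported weights, bounded real $f,\phi$, and all $\varepsilon>0$,
\begin{gather}
\label{e.1}|B(f,\phi)|\le6\max\{\mathbf T,\mathbf T_\ast\}\,\lVert f\rVert_\sigma\lVert\phi\rVert_w,\\
\label{e.2}\mathbf T\lesssim\sqrt{\mathbf A_2}+\mathbf H,\qquad \mathbf T_\ast\lesssim\sqrt{\mathbf A_2}+\mathbf H_\ast,\\
\label{e.3}\bigl|\langle H_{2\varepsilon}(f\sigma),\phi\rangle_w-B(f,\phi)\bigr|\le\sqrt{\mathbf A_2}\,\lVert f\rVert_\sigma\lVert\phi\rVert_w .
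\end{gather}
\end{theorem}

The central inequality \eqref{e.1} is proved in \S\ref{s.split} and \S\ref{s.bellman}, and \eqref{e.2} in \S\ref{s.tails}. The routine estimate \eqref{e.3} is left to \S\ref{s.trunc}.

\begin{proof}[Proof of Theorem~\ref{t.main}]
The lower bound for $\mathbf B$ is shown in \S\ref{s.nec}. For the upper bound, let $f,\phi$ be bounded, real, and supported in a compact interval $I^0$. Restricting both weights to $I^0$ does not change $\langle H_{\varepsilon,\delta}(f\sigma),\phi\rangle_w$. It does not increase $\mathbf A_2$, $\mathbf H$ or $\mathbf H_\ast$, because $I\cap I^0$ is an interval whenever $I$ is. If either restriction is zero, the form vanishes. Otherwise Theorem~\ref{t.three}, used with the parameters $\varepsilon/2$ and $\delta/2$, gives
\[
|\langle H_{\varepsilon,\delta}(f\sigma),\phi\rangle_w|\lesssim\bigl(\sqrt{\mathbf A_2}+\mathbf H+\mathbf H_\ast\bigr)\lVert f\rVert_\sigma\lVert\phi\rVert_w .
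\]
Duality yields \eqref{e.norm} for such $f$. The kernel of $H_{\varepsilon,\delta}$ is real, bounded and compactly supported, so truncating $f$ and applying Fatou's lemma extends the inequality to all of $L^2(\sigma)$.
\end{proof}

\section{The Splitting of the Bilinear Form}\label{s.split}

Fix $\varepsilon$. We introduce the mean and the variance of the boundary values of $\wt S$ with respect to $W$:
\[
\beta:=\frac{\Po[\wt SW]}{W},\qquad V:=\Po[\wt S^2W]-W\beta^2,\qquad \alpha:=\beta-\wt S .
\]
The dual functions $\beta_\ast,V_\ast,\alpha_\ast$ are obtained by exchanging $S$ and $W$. Since $W=\Po[W]$, we have $|\beta|\le\sup|\wt S|$. So all six functions are regular, and $V,V_\ast,\alpha,\alpha_\ast$ vanish on $\R$. Expanding the square shows that
\[
\Po[(\wt S-c)^2W]=V+W(\beta-c)^2,\qquad c\in\R .
\]
At a point $z$, the choice $c=\beta(z)$ shows that $V\ge0$. The choice $c=\wt S(z)$ turns \eqref{e.T} into
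\begin{equation}\label{e.T'}
V+W(\alpha^2+S^2)\le\mathbf T^2S .
\end{equation}
As $W\beta$ is harmonic, \eqref{e.square} gives
\begin{equation}\label{e.V}
\Delta V=-\Delta\bigl((W\beta)^2/W\bigr)=-2W|\nabla\beta|^2 .
\end{equation}

Thus the testing condition controls $\nabla\beta$, whereas the term that occurs in $\nabla\wt F$ is $u\nabla\wt S$. We therefore trade $\wt S$ for $\beta$, and set
\[
U:=\wt F+u\,(\beta-\wt S)=\wt F+u\alpha .
\]
The function $GU$ is regular, and on $\R$ it equals $\wt FG$, the integrand of $B(f,\phi)$.

\begin{lemma}\label{l.split}
In $\mathbb C_+$ we have the identity
\[
\tfrac12\Delta(GU)=W\,\nabla v\cdot(S\,\nabla^\perp u+\alpha\,\nabla u)+uW\,\nabla v\cdot\nabla\beta-vS\,\nabla u\cdot\nabla\beta_\ast .
\]
\end{lemma}

\begin{proof}
By \eqref{e.prod} with $A=G$ and $h=W$,
\begin{equation}\label{e.GU}
\Delta(GU)=2W\,\nabla v\cdot\nabla U+v\,\Delta(WU).
\end{equation}
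For the first term, \eqref{e.CR} and $F=uS$ give $\nabla\wt F-u\nabla\wt S=S\,\nabla^\perp u$. Hence
\[
\nabla U=S\,\nabla^\perp u+\alpha\,\nabla u+u\,\nabla\beta .
\]

For the second term we use, twice, that a product of holomorphic functions is holomorphic. First, $\wt SW+S\wt W$ is the imaginary part of $(S+i\wt S)(W+i\wt W)$. It is therefore regular and harmonic, and so equals its Poisson integral $W\beta+S\beta_\ast$. This says that $W\alpha=-S\alpha_\ast$. Consequently
\[
WU=W\wt F-F\alpha_\ast=(W\wt F+F\wt W)-F\beta_\ast .
\]
Second, the expression in parentheses is the imaginary part of $(F+i\wt F)(W+i\wt W)$, so it is harmonic. Since $S\beta_\ast$ is harmonic as well, \eqref{e.prod} with $A=F$ and $h=S$ yields
\[
\Delta(WU)=-\Delta(F\beta_\ast)=-2S\,\nabla u\cdot\nabla\beta_\ast .
\]
Substitute the formulas for $\nabla U$ and $\Delta(WU)$ in \eqref{e.GU}.
\end{proof}

\section{The Bellman Function}\label{s.bellman}

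We prove \eqref{e.1}. Multiplying $w$ by $\lambda^2$ multiplies $\mathbf T$, $\mathbf T_\ast$ and $\lVert\phi\rVert_w$ by $\lambda$, and $B(f,\phi)$ by $\lambda^2$. So we may assume that $\max\{\mathbf T,\mathbf T_\ast\}=1$. Then \eqref{e.T'} and its dual give
\begin{equation}\label{e.normal}
0\le V\le S,\qquad 0\le V_\ast\le W,\qquad W\sqrt{S^2+\alpha^2}\le\sqrt{SW}.
\end{equation}
Define the regular function
\[
\mathcal B:=\frac{F^2}S+\frac{2F^2}{S+V}+\frac{G^2}W+\frac{2G^2}{W+V_\ast}.
\]

\begin{lemma}\label{l.sub}
The function $\mathcal B-GU$ is subharmonic in $\mathbb C_+$.
\end{lemma}

\begin{proof}
The vectors $\nabla u$ and $\nabla^\perp u$ are orthogonal and of equal length. By \eqref{e.normal}, the first term on the right in Lemma~\ref{l.split} is therefore at most $\sqrt{SW}\,|\nabla u|\,|\nabla v|$. Applying $2ab\le a^2+b^2$ to each of the three terms, we get
\[
\Delta(GU)\le2S|\nabla u|^2+u^2W|\nabla\beta|^2+2W|\nabla v|^2+v^2S|\nabla\beta_\ast|^2 .
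\]
On the other hand, \eqref{e.square}, \eqref{e.V} and $V\le S$ give
\[
\Delta\frac{F^2}S=2S|\nabla u|^2,\qquad
\Delta\frac{2F^2}{S+V}\ge\frac{4F^2}{(S+V)^2}\,W|\nabla\beta|^2\ge u^2W|\nabla\beta|^2 .
\]
Adding these to their duals, we find that $\Delta\mathcal B\ge\Delta(GU)$.
\end{proof}

By \eqref{e.normal},
\[
|Gu\alpha|=|uv|\,W|\alpha|\le|uv|\sqrt{SW}\le\tfrac12(Su^2+Wv^2)\le\mathcal B,
\]
so that $\mathcal B-GU\ge-\wt FG$ throughout $\mathbb C_+$. On $\R$, the function $\mathcal B-GU$ equals
\[
h:=3F^2/S+3G^2/W-\wt FG .
\]
This is integrable over $\R$, by \eqref{e.CS} and because $\wt F$ is bounded and $G$ is integrable. Lemma~\ref{l.sub} and the maximum principle \eqref{e.max} now give
\[
-\pi t\,\wt F(it)\,G(it)\le\pi t\,\Po[h](it)=\int_\R\frac{t^2}{x^2+t^2}\,h(x)\,dx,\qquad t>0 .
\]
Let $t\to\infty$. The left side tends to zero, since $\wt F(it)$ and $G(it)$ are $O(1/t)$. Thus $\int_\R h\,dx\ge0$, and \eqref{e.CS} gives
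\[
B(f,\phi)\le3\lVert f\rVert_\sigma^2+3\lVert\phi\rVert_w^2 .
\]
Replacing $(f,\phi)$ by $(\pm\lambda f,\phi/\lambda)$ and optimizing over $\lambda>0$ proves \eqref{e.1}.

\section{Dominating the Poisson Testing Constant}\label{s.tails}

We prove the first inequality in \eqref{e.2}; the second is its dual. Fix $\varepsilon>0$, and let $b:=H_\varepsilon\sigma$, a bounded function.

\begin{lemma}\label{l.tails}
There is a constant $K\lesssim\sqrt{\mathbf A_2}+\mathbf H$ such that
\[
\Po\bigl((b-\Qo\sigma(z))^2\,w\bigr)(z)\le K^2\,\Po\sigma(z),\qquad\operatorname{Im}z\ge\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $z=x_0+it_0$. Replace $\sigma$ by $E\mapsto t_0^{-1}\sigma(x_0+t_0E)$, do the same for $w$, and replace $\varepsilon$ by $\varepsilon/t_0$. This preserves $\mathbf A_2$ and $\mathbf H$, and reduces us to $z=i$ and $\varepsilon\le1$. With $\rho(x):=\max\{1,|x|\}$ we have $p_1\simeq\rho^{-2}$, so the claim is that
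\begin{equation}\label{e.claim}
\int|b-\Qo\sigma(i)|^2\rho^{-2}\,dw\lesssim(\mathbf A_2+\mathbf H^2)\int\rho^{-2}\,d\sigma .
\end{equation}

For $j\ge0$ let $E_j:=\{2^{j-1}<\rho\le2^j\}$ and $I_j:=[-2^{j+1},2^{j+1}]$. The sets $E_j$ partition $\R$. If $x\in E_j$ and $y\notin I_j$, then $|x-y|\ge|y|/2>\varepsilon$. Therefore, for $x\in E_j$,
\begin{align*}
b(x)-\Qo\sigma(i)=H_\varepsilon(\sigma\mathbf 1_{I_j})(x)&+\frac1\pi\int_{I_j}\frac{y}{1+y^2}\,\sigma(dy)\\
&+\frac1\pi\int_{\R\setminus I_j}\frac{1+xy}{(x-y)(1+y^2)}\,\sigma(dy).
\end{align*}
In the first integral, the integrand is at most $1/\rho(y)$ in modulus, and $\rho(y)\le4\rho(x)$. In the second, it is at most $4\rho(x)/\rho(y)^2$, and $\rho(x)\le\rho(y)$. Hence, on $E_j$,
\[
|b-\Qo\sigma(i)|\lesssim|H_\varepsilon(\sigma\mathbf 1_{I_j})|+R,\qquad R(x):=\int\frac{\min\{\rho(x),\rho(y)\}}{\rho(y)^2}\,\sigma(dy).
\]
The testing condition \eqref{e.H} controls the first term:
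\[
\sum_{j\ge0}\int_{E_j}|H_\varepsilon(\sigma\mathbf 1_{I_j})|^2\rho^{-2}\,dw\le4\mathbf H^2\sum_{j\ge0}4^{-j}\sigma(I_j)\lesssim\mathbf H^2\int\rho^{-2}\,d\sigma .
\]

The $A_2$ condition controls $R$. Abbreviate $\ell=\rho(x)$, $m=\rho(y)$ and $n=\rho(y')$. Expanding the square and using the symmetry in $y,y'$, we have
\[
\int R^2\rho^{-2}\,dw\le2\int\Bigl[\iint_{n\ge m}\frac{\min\{\ell,m\}\min\{\ell,n\}}{\ell^2n^2}\,\sigma(dy')\,w(dx)\Bigr]\frac{\sigma(dy)}{m^2}.
\]
For $n\ge m$,
\[
\frac{\min\{\ell,m\}\min\{\ell,n\}}{\ell^2n^2}\le25m\int_m^\infty\frac{dt}{(t^2+\ell^2)(t^2+n^2)} .
\]
Indeed, if $\ell\le m$ it suffices to integrate over $[m,2m]$, and if $\ell>m$ it suffices to integrate over $[\tau,2\tau]$ with $\tau=\min\{\ell,n\}$. The last integrand is at most $\pi^2t^{-2}p_t(x)p_t(y')$. So the expression in square brackets is at most
\[
25\pi^2m\int_m^\infty\Po w(it)\,\Po\sigma(it)\,\frac{dt}{t^2}\le25\pi^2\mathbf A_2 .
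\]
This proves \eqref{e.claim}.
\end{proof}

It remains to pass to the smoothed weights. Fix $z\in\mathbb C_+$, and put $c:=\wt S(z)=\Qo\sigma(z+i\varepsilon)$ and $\mu:=(b-c)^2w$. For $x\in\R$, integrate the inequality
\[
(\wt S(x)-c)^2\le2(b(y)-\wt S(x))^2+2(b(y)-c)^2
\]
against $p_\varepsilon(x-y)\,w(dy)$. By Lemma~\ref{l.tails} at the point $x+i\varepsilon$,
\[
(\wt S(x)-c)^2\,W(x)\le2K^2S(x)+2\,\Po\mu(x+i\varepsilon).
\]
Take Poisson integrals at $z$, and use the lemma again at $z+i\varepsilon$:
\[
\Po[(\wt S-c)^2W](z)\le2K^2S(z)+2\,\Po\mu(z+i\varepsilon)\le4K^2S(z).
\]
Since also $S^2W\le\mathbf A_2S$, we conclude that $\mathbf T^2\le4K^2+\mathbf A_2$. This is \eqref{e.2}.

\section{The Remaining Estimates}

\subsection{The Truncations.}\label{s.trunc}
We prove \eqref{e.3}. By Fubini's theorem and $p_\varepsilon*q_\varepsilon=q_{2\varepsilon}$, we have $B(f,\phi)=\langle q_{2\varepsilon}*(f\sigma),\phi\rangle_w$. Checking the cases $|x|\le t$ and $|x|>t$ shows that
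\[
\Bigl|\frac{\mathbf 1_{|x|>t}}{\pi x}-q_t(x)\Bigr|\le p_t(x).
\]
So the left side of \eqref{e.3} is at most $\langle p_{2\varepsilon}*(|f|\sigma),|\phi|\rangle_w$. By Cauchy--Schwarz, \eqref{e.A2}, and Cauchy--Schwarz again,
\begin{equation}\label{e.poisson}
\begin{aligned}
\langle p_{2\varepsilon}*(|f|\sigma),|\phi|\rangle_w
&=\int_\R\bigl(p_\varepsilon*(|f|\sigma)\bigr)\bigl(p_\varepsilon*(|\phi|w)\bigr)\,dx\\
&\le\int_\R\sqrt{SW}\,\bigl(p_\varepsilon*(f^2\sigma)\bigr)^{1/2}\bigl(p_\varepsilon*(\phi^2w)\bigr)^{1/2}dx\\
&\le\sqrt{\mathbf A_2}\,\lVert f\rVert_\sigma\lVert\phi\rVert_w .
\end{aligned}
\end{equation}

\subsection{The Necessity of the Conditions.}\label{s.nec}
Let $\sigma,w$ be any weights with no common point mass. Clearly $\mathbf H\le\mathbf B$. The truncated kernels are antisymmetric, so duality gives $\mathbf H_\ast\le\mathbf B$.

To bound $\mathbf A_2$, fix $z\in\mathbb C_+$ with $\operatorname{Im}z=t$, and a bounded interval $I$. Put $\xi(x):=(x-\bar z)/(x-z)$ and $k(x):=\mathbf 1_I(x)/(x-\bar z)$. Then $|\xi|=1$ on $\R$, and
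\[
\frac{\xi(x)-\xi(y)}{x-y}=\frac{-2it}{(x-z)(y-z)} .
\]
It follows that
\begin{multline*}
\frac{2t}\pi\iint_{\varepsilon<|x-y|\le\delta}|k(x)|^2|k(y)|^2\,\sigma(dy)\,w(dx)\\
=\Bigl|\int\bigl(\xi\,H_{\varepsilon,\delta}(k\sigma)-H_{\varepsilon,\delta}(\xi k\sigma)\bigr)\,k\,dw\Bigr|\le2\mathbf B\,\lVert k\rVert_\sigma\lVert k\rVert_w .
\end{multline*}
The diagonal is $\sigma\times w$-null, because there is no common point mass. Letting $\varepsilon\to0$ and $\delta\to\infty$, we obtain $\frac t\pi\lVert k\rVert_\sigma\lVert k\rVert_w\le\mathbf B$. Squared, this reads $\Po(\sigma\mathbf 1_I)(z)\,\Po(w\mathbf 1_I)(z)\le\mathbf B^2$. Let $I$ increase to $\R$ to get $\mathbf A_2\le\mathbf B^2$. The proof of Theorem~\ref{t.main} is complete.

\begin{remark}\label{r.trunc}
The usual smooth or tangent-line truncations at scales $\varepsilon,\delta$ have kernels that differ from that of $H_{\varepsilon,\delta}$ by $O(p_\varepsilon+p_\delta)$. The estimate \eqref{e.poisson} holds for arbitrary weights, so such a change alters $\mathbf B,\mathbf H,\mathbf H_\ast$ by $O(\sqrt{\mathbf A_2})$. The argument of \S\ref{s.nec} uses only that the cutoff is symmetric, bounded, and tends to $1$ off the diagonal. Hence Theorem~\ref{t.main} holds for these truncations as well.
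\end{remark}

\begin{thebibliography}{99}

\bibitem{GV} R.~F. Gundy and N.~Th. Varopoulos, \emph{Les transformations de Riesz et les int\'egrales stochastiques}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{289} (1979), A13--A16.

\bibitem{H} T.~P. Hyt\"onen, \emph{The two-weight inequality for the Hilbert transform with general measures}, Proc. Lond. Math. Soc. \textbf{117} (2018), 483--526; arXiv:1312.0843.

\bibitem{L} M.~T. Lacey, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, II}, Duke Math. J. \textbf{163} (2014), 2821--2840; arXiv:1301.4663.

\bibitem{Primer} M.~T. Lacey, \emph{The two weight inequality for the Hilbert transform: a primer}, arXiv:1304.5004.

\bibitem{LSSU1} M.~T. Lacey, E.~T. Sawyer, C.-Y. Shen and I.~Uriarte-Tuero, \emph{The two weight inequality for Hilbert transform, coronas, and energy conditions}, arXiv:1108.2319.

\bibitem{LSSU2} M.~T. Lacey, E.~T. Sawyer, C.-Y. Shen and I.~Uriarte-Tuero, \emph{Two-weight inequality for the Hilbert transform: a real variable characterization, I}, Duke Math. J. \textbf{163} (2014), 2795--2820; arXiv:1201.4319.

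\bibitem{LSU} M.~T. Lacey, E.~T. Sawyer and I.~Uriarte-Tuero, \emph{A two weight inequality for the Hilbert transform assuming an energy hypothesis}, J. Funct. Anal. \textbf{263} (2012), 305--363; arXiv:1001.4043.

\bibitem{LSSW} J.~Li, C.-Y. Shen, E.~T. Sawyer and B.~D. Wick, \emph{Two-weight $T1$ theorem for fractional Riesz transforms: one measure supported on a $C^{1,\mathrm{Dini}}$ curve}, arXiv:2610.16123.

\bibitem{M} B.~Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. \textbf{44} (1972), 31--38.

\bibitem{NTV1} F.~Nazarov, S.~Treil and A.~Volberg, \emph{The Bellman functions and two-weight inequalities for Haar multipliers}, J. Amer. Math. Soc. \textbf{12} (1999), 909--928; arXiv:math/9711209.

\bibitem{NTV2} F.~Nazarov, S.~Treil and A.~Volberg, \emph{Two weight inequalities for individual Haar multipliers and other well localized operators}, Math. Res. Lett. \textbf{15} (2008), 583--597.

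\bibitem{NTV3} F.~Nazarov, S.~Treil and A.~Volberg, \emph{Two weight estimate for the Hilbert transform and corona decomposition for non-doubling measures}, arXiv:1003.1596.

\bibitem{NV} F.~Nazarov and A.~Volberg, \emph{The Bellman function, the two-weight Hilbert transform, and embeddings of the model spaces $K_\theta$}, J. Anal. Math. \textbf{87} (2002), 385--414.

\bibitem{PW} S.~Petermichl and J.~Wittwer, \emph{A sharp estimate for the weighted Hilbert transform via Bellman functions}, Michigan Math. J. \textbf{50} (2002), 71--87.

\bibitem{V} A.~Volberg, \emph{Calder\'on--Zygmund capacities and operators on nonhomogeneous spaces}, CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

\end{thebibliography}

\end{document}
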